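# The Harris–Viehmann conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Harris–Viehmann conjecture on the cohomology of non-basic local Shimura varieties, for every connected reductive group over a $p$-adic field and without assuming Hodge–Newton reducibility. We deduce it from a more general theorem: on the Grothendieck group of $\mathrm{Bun}_G$, Hecke operators commute with stratum-by-stratum parabolic induction, compatibly with the Weil group action. The main step shows that, after a generic unramified twist, the geometric Eisenstein series of a finite length representation is supported on a single Newton stratum.

## 1. Introduction

Let $F/\mathbb Q_p$ be a finite extension with residue field $\mathbb F_q$. Let $\ell\ne p$ and $\Lambda=\overline{\mathbb Q}_\ell$. Fix an isomorphism $\Lambda\cong\mathbb C$, and hence a square root of $q$. We write $\operatorname{ind}$ for unnormalized and $\operatorname{Ind}$ for normalized parabolic induction.

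Let $(G,b,\mu)$ be a local Shimura datum [RV]. Thus $G$ is a connected reductive group over $F$, $\mu$ is a conjugacy class of minuscule cocharacters with reflex field $E$, and $b\in G(\breve F)$ has class in $B(G,\mu)$. Let $G_b$ be the $\sigma$-centralizer of $b$. The local Shimura variety is a tower $(\mathcal M_K)_{K\subset G(F)}$ of smooth rigid spaces of dimension $d_\mu=\langle2\rho_G,\mu\rangle$ [SW]. For a finite length smooth representation $\tau$ of $G_b(F)$, put

$$\mathrm{Mant}_{G,b,\mu}(\tau)=\sum_{i,j}(-1)^{i+j}\varinjlim_K\mathrm{Ext}^j_{G_b(F)}\big(H^i_c(\mathcal M_{K,\mathbb C_p},\Lambda),\tau\big)(-d_\mu).$$

This is a virtual admissible representation of $G(F)\times W_E$.

Let $P=LU$ be a parabolic subgroup of $G$ such that $b\in L(\breve F)$ and the Newton cocharacter $\nu_b$ has only negative weights on $\operatorname{Lie}U$. Then $L_b=G_b$. For example, if $G$ is quasi-split and $\nu_b$ is dominant, $L$ may be any standard Levi subgroup containing the centralizer of $\nu_b$, with $P$ opposite to the standard parabolic.

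Let $I$ be the set of $L$-conjugacy classes $\mu'\subset\mu$ with $b\in B(L,\mu')$. The group $W_E$ permutes $I$, with stabilizers $W_{E_{\mu'}}$. Choose a Borel subgroup of $G_{\bar F}$ in the parabolic opposite to $P$, with maximal torus in $L$. Take $\mu$ dominant and $\mu'$ dominant for $L$, and put $n(\mu')=\langle\rho_G,\mu-\mu'\rangle\in\mathbb Z_{\ge0}$.

**Theorem 1 (Harris–Viehmann conjecture).** *For every $(G,b,\mu)$, $P$ and $\tau$ as above,*

$$\mathrm{Mant}_{G,b,\mu}(\tau)=\sum_{\mu'\in I/W_E}\operatorname{ind}_{P(F)\times W_{E_{\mu'}}}^{G(F)\times W_E}\ \mathrm{Mant}_{L,b,\mu'}(\tau)\big(-n(\mu')\big)$$

*as virtual representations of $G(F)\times W_E$.*

The conjecture is due to Harris [Har], as modified by Viehmann [RV, Conjecture 8.4]. The Tate twist is Bertoloni Meli's correction [BM, Conjecture 3.2.1]. Our choice between $P$ and its opposite is that of [HI].

### Previous results

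The conjecture has mostly been studied for *Hodge–Newton reducible* data, where the space itself is parabolically induced. Cases were proved by Boyer [Bo], Mantovan [Man], Shen [Sh], Hong [Hon], Hansen [Han], Gaisin–Imai [GI] and Nair–Zhou [NZ]. Hamann–Imai [HI, Theorem 1.11] proved the Hodge–Newton reducible case for all quasi-split groups. Beyond that case, Nguyen [Ng] proved it for $\mathrm{GL}_n$ and representations with suitably generic $L$-parameters.

Theorem 1 has no hypothesis on the group, the Hodge polygon or the representation. For instance, take $\mathrm{GL}_5$, $\mu=(1,1,0,0,0)$ and $\nu_b=(\frac12,\frac12,\frac13,\frac13,\frac13)$. This datum is Hodge–Newton irreducible. Theorem 1 expresses its cohomology through the Lubin–Tate towers of heights $2$ and $3$, with $n(\mu')=1$.

### The general theorem

Let $\mathrm{Bun}_G$ be the stack of $G$-bundles on the Fargues–Fontaine curve. Write $i_{b!}$ and $i_b^*$ for extension by zero from, and restriction to, the stratum of $b\in B(G)$, normalized as in §2. Let $E/F$ be any finite extension, $V$ a representation of $\widehat G\rtimes W_E$, and $T_V$ the associated Hecke operator. For $b,b'\in B(G)$, put

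$$R_G(b,b',V)[\pi]=\big[\,i_{b'}^*\,T_V\,i_{b!}\pi\,\big].$$

This virtual representation of $G_{b'}(F)\times W_E$ is the Euler characteristic of the $\pi$-part of the intersection cohomology of a space of local shtukas.

If $M\subset G$ is a Levi subgroup and $c\in B(M)$ maps to $b$, then $M_c$ is a Levi subgroup of $G_b$. A parabolic $P$ with Levi factor $M$ gives a parabolic $P_c\subset G_b$ with Levi factor $M_c$.

**Theorem 2.** *Let $M\subset G$ be any Levi subgroup, let $c\in B(M)$ have image $b$, and let $\pi$ be a finite length representation of $M_c(F)$. For all $V$ and all $b'\in B(G)$,*

$$R_G(b,b',V)\big[\operatorname{Ind}_{M_c}^{G_b}\pi\big]=\sum_{c'\in B(M),\ c'\mapsto b'}\operatorname{Ind}_{M_{c'}}^{G_{b'}}\,R_M(c,c',V|_M)[\pi].$$

Here $V|_M$ is the restriction to $\widehat M\rtimes W_E$. Theorem 1 is the case where $V$ is minuscule, $b'=1$ and $M_c=G_b$. Theorem 2 also applies to basic $b$, where it computes the cohomology at parabolically induced representations.

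Both theorems rest on a computation of the geometric Eisenstein functor $\mathrm{Eis}_P$.

**Theorem 3.** *Let $M,c,b,\pi$ be as in Theorem 2, and let $P$ be any parabolic with Levi factor $M$.*

*(a) For a Zariski generic unramified character $\chi$ of $M$,*
$$\mathrm{Eis}_P\big(i_{c!}(\pi\chi)\big)\cong i_{b!}\operatorname{Ind}_{P_c}^{G_b}(\pi\chi).$$

*(b) Without any genericity assumption, $[\mathrm{Eis}_P(i_{c!}\pi)]=[i_{b!}\operatorname{Ind}_{P_c}^{G_b}\pi]$ in the Grothendieck group. In particular this class is independent of $P$.*

### Method

The sheaf $i_{b!}\tau$ is an Eisenstein series, and $T_V\mathrm{Eis}_P$ is filtered by Eisenstein series. In the Hodge–Newton reducible case, only the expected terms meet the trivial stratum. In general other terms meet it too, because the trivial bundle has $P$-reductions of nonzero degree. We must show that they contribute zero.

We do not compute their cohomology. Instead we compare $\mathrm{Eis}_P$ with $\mathrm{Eis}_{P'}$ for two parabolics with the same Levi factor $M$, after a generic twist. On the trivial stratum of $\mathrm{Bun}_M$ the comparison is the classical intertwining operator. Induction on $M$ extends it to the neutral component. A Frobenius eigenspace of a Hecke operator then carries it to every other component. For a suitable $P'$, the two supports are bounded in opposite directions, which leaves a single stratum. Finally, traces are regular functions of the twist.

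The filtration on $T_V\mathrm{Eis}_P$ goes back to Braverman–Gaitsgory [BG]. On the Fargues–Fontaine curve it is due to Hamann [Ham] for Borel subgroups; he also uses the Weil group action to split it at generic parameters. The general Hecke compatibility, with applications to local Shimura varieties, is announced in [HHS] for a sequel. We prove the form we need in §4 and claim no novelty for it. Continuity in unramified twists is used in a related way in [HKW]. The main new argument is in §5. We use neither global methods nor any case of the local Langlands correspondence beyond class field theory.

## 2. Setting and quoted results

### 2.1. Bundles

Let $\Gamma=\mathrm{Gal}(\bar F/F)$. The components $\mathrm{Bun}_G^\alpha$ are indexed by the Kottwitz invariant $\alpha\in\pi_1(G)_\Gamma$. The strata $j_b:\mathrm{Bun}_G^b\to\mathrm{Bun}_G$ are indexed by $b\in B(G)$. The bundle $\mathcal E_b$ has Harder–Narasimhan slopes $-\nu_b$, and "slope" always means Harder–Narasimhan slope. We write $b'\le b$ if $\kappa(b')=\kappa(b)$ and $\nu_{b'}\le\nu_b$. For a representation $N$ and a torsor $\mathcal E$, the associated vector bundle is $N(\mathcal E)$.

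Let $P=MU\subset G$ be a parabolic, possibly $G$ itself, and let $c\in M(\breve F)$. For an $M$-stable subspace $\mathfrak n\subset\mathfrak g$, write
$$\mathfrak n(\mathcal E_c)=\mathfrak n^+\oplus\mathfrak n^0\oplus\mathfrak n^-$$
according to the sign of the slopes. Each such bundle $\mathcal N$ comes from an isocrystal with an action of $M_c(F)$. Taking the determinant on this isocrystal, define the shifted character
$$\omega(\mathcal N)=|\det(\,\cdot\mid\mathcal N)|^{1/2}[-\deg\mathcal N].$$
It is multiplicative in direct sums, and $\omega(\mathcal N^\vee)=\omega(\mathcal N)^{-1}$. For $M=G$ and $c=b$, we write
$$\omega(\mathfrak g^+)=\delta_b^{-1/2}[-d_b],\qquad d_b=\deg\mathfrak g^+=\langle2\rho_G,\nu_b\rangle.$$

### 2.2. Sheaves

We use the sheaf theory of [HHS], namely the $\ell$-adic base change of the six-functor formalism of [Sch]. It satisfies base change, the projection formula and excision. On $\mathrm{Bun}_G$ it agrees with $D_{\mathrm{lis}}$ of [FS]. Coefficients are $\Lambda$, except once in §6, where they are a $\Lambda$-algebra.

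We recall the following from [FS, §VII.7] and [Sch, §3].

- $D(\mathrm{Bun}_G^b)$ is the derived category of smooth representations of $G_b(F)$.
- A sheaf is compact if and only if its stalks are compact and almost all zero.
- A sheaf is universally locally acyclic (ULA) if and only if the $K$-invariants of each stalk form a perfect complex, for all open pro-$p$ subgroups $K$.
- $R\mathrm{Hom}$ from a compact sheaf to a ULA sheaf is perfect.

Call a sheaf *finite* if it is compact and ULA. Over $\Lambda$, this means that almost all stalks vanish and the total cohomology of each stalk has finite length. Finite sheaves have finite-dimensional endomorphism algebras.

We normalize the functors attached to a stratum by
$$i_{b!}\pi=j_{b!}\big(\pi\otimes\omega(\mathfrak g^+)\big),\qquad i_b^*A=j_b^*A\otimes\omega(\mathfrak g^+)^{-1}.$$
Every finite sheaf is an iterated extension of shifts of sheaves $i_{b!}\pi$ with $\pi$ irreducible. Its class $[A]$ in the Grothendieck group is therefore given by the collection of virtual representations $[i_b^*A]$.

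Let $\widetilde P_c$ be the automorphism group of the $P$-bundle $\mathcal E_c\times^MP$. It is an extension of $P_c(F)$ by an iterated extension of the positive Banach–Colmez spaces attached to the pieces of $\mathfrak p^+$; see [FS, §III.5]. The cohomology of these spaces, with its group action, is computed in [HI, §2]. For $a:[*/\widetilde P_c]\to[*/P_c(F)]$ it gives

$$a_!a^*\sigma\cong\sigma\otimes\omega(\mathfrak p^+)^{-2}.\tag{2.1}$$

For $P=G$ this applies to $\mathrm{Bun}_G^b=[*/\widetilde G_b]$; compare [HI, Corollary 1.7].

### 2.3. Unramified twists

Let $X_M=\mathrm{Hom}_F(M,\mathbb G_m)\otimes\Lambda^\times$. This is a torus with character group $\pi_1(M)_\Gamma$ modulo torsion. A statement holds for *generic* $\chi\in X_M$ if it holds on a nonempty Zariski open subset.

An element $\chi=\sum\xi_i\otimes z_i$ defines the character $\prod z_i^{\mathrm{val}\circ\xi_i}$ of every $M_c(F)$. By pullback from $\mathrm{Bun}_{\mathbb G_m}$ it also defines a rank one local system on $\mathrm{Bun}_M$. We write $A\chi$ for the twist of a sheaf $A$. Put $\xi_P=\det(\mathrm{Ad}\mid\mathfrak u)$ and $\delta_P^{1/2}=\xi_P\otimes q^{-1/2}\in X_M$.

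We need one classical fact. If $\pi$ is an irreducible representation of $M(F)$ and $P,P'$ have Levi factor $M$, then

$$\operatorname{Ind}_P^G(\pi\chi)\cong\operatorname{Ind}_{P'}^G(\pi\chi)\quad\text{for generic }\chi\in X_M.\tag{2.2}$$

Indeed, both sides are generically irreducible, and the standard intertwining operator is rational in $\chi$ and nonzero. See [Wal, §§IV.1, IV.3] and [Dat, Theorem 5.1].

### 2.4. Hecke operators

Put $\mathrm{Div}=\mathrm{Div}^1_E$. For $H=G,P,M$, let $\mathrm{Hck}_H$ classify modifications $\mathcal E\dashrightarrow\mathcal E'$ of $H$-bundles at a point $D$ of $\mathrm{Div}$. Let $h$ send a modification to $\mathcal E$, and let $h'$ send it to $(\mathcal E',D)$. We identify the fibres of $h'$ with the affine Grassmannian $\mathrm{Gr}_H$. Thus for $\mathbb G_m$, a modification of type $n$ has $\mathcal E=\mathcal E'(-nD)$.

Representations of $\widehat G\rtimes W_E$ are finite-dimensional, algebraic on $\widehat G$, and trivial on an open subgroup of finite index in $W_E$. Such a $V$ has a Satake sheaf $\mathcal S_V$, normalized by half Tate twists. For the minuscule representation $r_\mu$, it is $\Lambda[d_\mu](d_\mu/2)$ on the Schubert variety of $\mu$. Put
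$$T_V(A)=h'_!(h^*A\otimes\mathcal S_V)\in D(\mathrm{Bun}_G\times\mathrm{Div})=D(\mathrm{Bun}_G)\otimes_\Lambda D(\mathrm{Div}).$$

Taking the $\ell$-adic realization of the second factor makes $T_V(A)$ a sheaf on $\mathrm{Bun}_G$ with an action of $W_E$. This is the Hecke operator of [FS, §IX.2]; see [Sch]. Functors acting on the first factor respect this action. We never use the topology of $W_E$. The functor $T_V$ preserves finite sheaves, and $T_VT_{V'}\cong T_{V\otimes V'}$ on underlying sheaves [FS, §IX.2].

Decompose $V|_M=\bigoplus_\beta V_\beta$ under $Z(\widehat M)^\Gamma$, where $\beta\in\pi_1(M)_\Gamma$. We say that $V_\beta$ has *degree* $\beta$. The operator $T_{V_\beta}$ carries sheaves on $\mathrm{Bun}_M^\alpha$ to sheaves on $\mathrm{Bun}_M^{\alpha-\beta}$.

For $m\in\mathbb Z$, let $V^m$ be the sum of the $V_\beta$ with $\langle\xi_P,\beta\rangle=m$. Let $\mathrm{Gr}_M^m$ and $\mathrm{Gr}_P^m$ be the corresponding unions of components. The maps $\mathrm{Gr}_P^m\to\mathrm{Gr}_G$ form a locally closed stratification [FS, Proposition VI.3.1]. The compatibility of geometric Satake with constant terms ([FS, Proposition VI.7.13, §VI.11], [Sch, §5]) says that, $L^+M$-equivariantly over $\mathrm{Div}$,

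$$(\mathrm{Gr}_P^m\to\mathrm{Gr}_M^m)_!\,\mathcal S_V\cong\mathcal S_{V^m}[-m](-m/2).\tag{2.3}$$

### 2.5. Eisenstein series

Consider $\mathrm{Bun}_M\xleftarrow{\mathsf q}\mathrm{Bun}_P\xrightarrow{\mathsf p}\mathrm{Bun}_G$. For $A$ on $\mathrm{Bun}_M^\alpha$, put
$$\mathrm{Eis}_P(A)=\mathsf p_!\mathsf q^*\big(A\delta_P^{1/2}\big)[\langle\xi_P,\alpha\rangle].$$
We use the following facts.

- The preimage of $\mathrm{Bun}_M^\alpha$ in $\mathrm{Bun}_P$ is connected [HHS, §2.1]. It therefore maps to the component of $\mathrm{Bun}_G$ indexed by the image of $\alpha$.
- Over any $\Lambda$-algebra, $\mathrm{Eis}_P$ preserves compact sheaves, and it sends ULA sheaves supported on finitely many components to ULA sheaves [HHS, Theorem 1.2.1]. In particular it preserves finite sheaves.
- For a parabolic $R\subset M$, we have $\mathrm{Eis}_{RU}^G\cong\mathrm{Eis}_P^G\circ\mathrm{Eis}_R^M$ [HI, Lemma 4.19].
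- $\mathrm{Eis}_P$ commutes with twists by $X_G$, by the projection formula.

## 3. Stalks of Eisenstein series

For a vector bundle $\mathcal V$ on the curve over a geometric point and $s\in\mathbb R$, put
$$f_s(\mathcal V)=\max_{\mathcal V'\subset\mathcal V}(\deg\mathcal V'-s\operatorname{rk}\mathcal V'),$$
where $\mathcal V'$ runs over coherent subsheaves. This is the Legendre transform of the Harder–Narasimhan polygon. For irrational $s$, the unique maximizer is $\mathcal V^{>s}$.

Given an exact sequence $0\to\mathcal A\to\mathcal V\to\mathcal B\to0$, intersect a subsheaf with $\mathcal A$ and project it to $\mathcal B$. This gives

$$f_s(\mathcal V)\le f_s(\mathcal A)+f_s(\mathcal B).\tag{3.1}$$

**Lemma 3.1.** *A finite filtration of $\mathcal V$ by subbundles with $\operatorname{gr}\mathcal V\cong\mathcal V$ is split.*

*Proof.* The hypothesis forces equality in (3.1), for all $s$, at each step of the filtration. So it suffices to split a short exact sequence for which equality always holds. By uniqueness of maximizers, the sequence
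$$0\to\mathcal A^{>s}\to\mathcal V^{>s}\to\mathcal B^{>s}\to0$$
is then exact for all irrational $s$. Write $\mathcal B=\bigoplus_t\mathcal B_t$ with $\mathcal B_t$ semistable of slope $t$, and take $s$ slightly smaller than $t$. Since $\mathrm{Ext}^1(\mathcal B_t,\mathcal A^{\ge t})=0$, the summand $\mathcal B_t$ lifts to $\mathcal V$. ∎

**Proposition 3.2.** *Let $c\in B(M)$ have image $b$, and let $\pi\in D(M_c(F))$.*

1. *$\mathrm{Eis}_P(i_{c!}\pi)$ is supported on $\{b'\le b\}$.*
2. *$i_b^*\mathrm{Eis}_P(i_{c!}\pi)\cong\operatorname{Ind}_{P_c}^{G_b}\pi$, functorially in $\pi$.*
3. *If $\mathfrak u(\mathcal E_c)$ has slopes $\ge0$, then $\mathrm{Eis}_P(i_{c!}\pi)\cong i_{b!}\operatorname{Ind}_{P_c}^{G_b}\pi$.*
4. *If moreover $c$ is basic in $M$, then for every sheaf $B$ on $\mathrm{Bun}_M^{\kappa(c)}$, the sheaf $\mathrm{Eis}_P(B)$ is supported on $\{b':d_{b'}\ge d_b\}$.*

*Proof.* Choose an $F$-rational cocharacter $\lambda$ of the centre of $M$ with positive weights on $\mathfrak u$.

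(1) Let $\mathcal E$ be a $P$-bundle over a geometric point, with $M$-bundle $\mathcal E_c$ and $G$-bundle $\mathcal E_{b'}$. For every representation $N$ of $G$, the weights of $\lambda$ define a filtration of $N(\mathcal E_{b'})$ with associated graded $N(\mathcal E_b)$. By (3.1) and [RR, Lemma 2.2], we get $\nu_{b'}\le\nu_b$. The Kottwitz invariants agree by §2.5.

(2) Put $z=d\lambda(1)\in\mathfrak m$. Since $F$ has characteristic zero, the adjoint action identifies $P/M$ with $z+\mathfrak u$. A reduction of a $P$-bundle $\mathcal E$ to $M$ is therefore the same as a lift of the section $z$ along $\mathfrak p(\mathcal E)\to\mathfrak m(\mathcal E)$.

Let $Y\subset\mathrm{Bun}_P$ be the locus where the $M$-bundle has type $c$ and the $G$-bundle has type $b$. We claim that $Y=[*/\widetilde P_c]$.

At a geometric point of $Y$, Lemma 3.1 applies to $\mathfrak g(\mathcal E)$. So $z$ lifts, and $\mathcal E$ reduces to $M$. Over a perfectoid space $S\to Y$, the bundles $\mathfrak u(\mathcal E)$, $\mathfrak p(\mathcal E)$ and $\mathfrak m(\mathcal E)$ consequently have constant polygons. They thus have relative Harder–Narasimhan filtrations [FS, Theorem II.2.19]. The sequence
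$$0\to\mathfrak u(\mathcal E)^{\ge0}\to\mathfrak p(\mathcal E)^{\ge0}\to\mathfrak m(\mathcal E)^{\ge0}\to0$$
is exact, as one checks at geometric points. The obstruction to lifting $z$ lies in $H^1$ of the first term. It vanishes pro-étale locally on $S$ by [FS, Proposition II.3.4]. This proves the claim.

By base change, $j_b^*\mathrm{Eis}_P(i_{c!}\pi)$ is the $!$-pushforward of $\pi\otimes\omega(\mathfrak m^+)\omega(\mathfrak u)$ along $[*/\widetilde P_c]\to[*/\widetilde G_b]$. Push further to $[*/G_b(F)]$, and factor the composite through $[*/P_c(F)]$. Applying (2.1) to both $P$ and $G$ gives
$$i_b^*\mathrm{Eis}_P(i_{c!}\pi)\cong\operatorname{ind}_{P_c}^{G_b}\big(\pi\otimes\omega(\mathfrak m^+)\,\omega(\mathfrak u)\,\omega(\mathfrak p^+)^{-2}\,\omega(\mathfrak g^+)\big).$$
Now $\mathfrak p^+=\mathfrak m^+\oplus\mathfrak u^+$ and $\mathfrak g^+=\mathfrak p^+\oplus(\mathfrak u^-)^\vee$. The product of the four factors is therefore $\omega(\mathfrak u^0)=\delta_{P_c}^{1/2}$, as required.

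(3) For $\mathcal E$ as in (1), the bundle $\mathfrak u(\mathcal E)$ is filtered with associated graded $\mathfrak u(\mathcal E_c)$. Hence $H^1(\mathfrak u(\mathcal E))=0$. So $z$ lifts and $b'=b$. Now apply (2).

(4) Here $\mathfrak g^+=\mathfrak u^+$, so $\deg\mathfrak u(\mathcal E_c)=d_b$. Every $P$-bundle $\mathcal E$ in the same component has $\deg\mathfrak u(\mathcal E)=d_b$. If its $G$-bundle has type $b'$, then $d_{b'}=f_0(\mathfrak g(\mathcal E))\ge d_b$. ∎

Suppose that $M$ is quasi-split. By [Ko, §6], any $c\in B(M)$ comes from a basic class $c_0\in B(M_0)$, where $M_0\subset M$ is the centralizer of an $F$-rational representative of $\nu_c$. We have $(M_0)_{c_0}=M_c$. Let $R\subset M$ be the parabolic with Levi factor $M_0$ whose unipotent radical has positive slopes. Proposition 3.2(3) gives

$$i_{c!}\pi\cong\mathrm{Eis}_R^M(i_{c_0!}\pi).\tag{3.2}$$

## 4. Hecke operators on Eisenstein series

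**Lemma 4.1.** *Let $W$ be a representation of $\widehat M\rtimes W_E$ of degree $\beta$, and let $\chi\in X_M$. Then*
$$T_W(A\chi)\cong T_W(A)\chi\otimes\chi_\beta,$$
*where $\chi_\beta$ is the restriction to $W_E$ of the unramified character of $W_F$ sending geometric Frobenius to $\beta(\chi)$. For $\chi=\delta_P^{1/2}$, the character $\chi_\beta$ is the Tate twist $(\langle\xi_P,\beta\rangle/2)$.*

*Proof.* Compare [HI, Proposition 1.10]. We may take $\chi=\xi\otimes z$. On the support of $\mathcal S_W$ we have
$$\xi(\mathcal E)=\xi(\mathcal E')(-\langle\xi,\beta\rangle D).$$
The $F^\times$-torsor $\mathrm{Isom}(\mathcal O(-1),\mathcal O(-D))$ over $\mathrm{Div}^1_F$ is the Lubin–Tate torsor [FS, §II.2.1]. Its monodromy is the reciprocity map sending geometric Frobenius elements to uniformizers. Hence $h^*\chi\cong h'^*(\chi\boxtimes\chi_\beta)$ on this support. Apply the projection formula. ∎

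**Proposition 4.2.** *For a finite sheaf $A$ on $\mathrm{Bun}_M$, the sheaf $T_V\mathrm{Eis}_P(A)$ has a finite $W_E$-equivariant filtration with graded pieces $\mathrm{Eis}_P(T_{V_\beta}A)$.*

*Proof.* We may assume that $A$ lives on $\mathrm{Bun}_M^\alpha$. Put $A'=A\delta_P^{1/2}[\langle\xi_P,\alpha\rangle]$. We omit evident pullbacks from the notation. By base change, $T_V\mathrm{Eis}_P(A)$ is the $!$-pushforward of $A'\otimes\mathcal S_V$ from
$$Z=\mathrm{Bun}_P\times_{\mathrm{Bun}_G,h}\mathrm{Hck}_G.$$

Over $\mathrm{Bun}_P\times\mathrm{Div}$, the map $\mathrm{Hck}_P\to Z$ is a twisted form of $\mathrm{Gr}_P\to\mathrm{Gr}_G$. So the substacks $\mathrm{Hck}_P^m$ stratify $Z$, and finitely many of them meet the support of $\mathcal S_V$. Excision gives a finite filtration over $\mathrm{Bun}_G\times\mathrm{Div}$. Its $m$-th piece is the pushforward of $A'\otimes\mathcal S_V$ along
$$\mathrm{Hck}_P^m\xrightarrow{\,r\,}Y^m\longrightarrow\mathrm{Bun}_P\times\mathrm{Div}\xrightarrow{\mathsf p\times\mathrm{id}}\mathrm{Bun}_G\times\mathrm{Div},$$
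where
$$Y^m=\mathrm{Hck}_M^m\times_{h',\,\mathrm{Bun}_M\times\mathrm{Div}}(\mathrm{Bun}_P\times\mathrm{Div}).$$
The sheaf $A'$ is pulled back from $Y^m$, through $h:\mathrm{Hck}_M\to\mathrm{Bun}_M$.

By Beauville–Laszlo gluing, $r$ is a base change of
$$r_0:[L^+P\backslash\mathrm{Gr}_P^m]\to[L^+P\backslash\mathrm{Gr}_M^m].$$
We claim that $r_{0!}\mathcal S_V$ is the pullback of $\mathcal S_{V^m}[-m](-m/2)$ along
$$g:[L^+P\backslash\mathrm{Gr}_M^m]\to[L^+M\backslash\mathrm{Gr}_M^m].$$

All supports are bounded, so we may replace the loop groups by finite jet quotients [FS, §VI.4]. The inclusion $M\subset P$ gives a section $s$ of $g$. The fibre of $s$ is a jet group of $U$, an iterated extension of vector groups. Hence $s^*$ is fully faithful. It therefore suffices to check the claim after applying $s^*$, and there it is (2.3).

By the projection formula and base change, the $m$-th piece is
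$$(\mathsf p\times\mathrm{id})_!(\mathsf q\times\mathrm{id})^*\,T_{V^m}(A\delta_P^{1/2})\,[\langle\xi_P,\alpha\rangle-m](-m/2).$$
Lemma 4.1 moves $\delta_P^{1/2}$ past $T_{V^m}$ and cancels the Tate twist. For each $\beta$ occurring in $V^m$, the shift equals $\langle\xi_P,\alpha-\beta\rangle$. So this piece is $\bigoplus_\beta\mathrm{Eis}_P(T_{V_\beta}A)$, summed over those $\beta$. ∎

## 5. Generic Eisenstein series

Write $\langle C\rangle$ for the smallest full subcategory containing $C$ and closed under shifts, cones and direct summands. An exact functor $\Phi$ sends $\langle C\rangle$ into $\langle\Phi C\rangle$. In particular, every object of $\langle C\rangle$ is supported on the strata where $C$ has a nonzero stalk.

**Proposition 5.1.** *Let $G$ be quasi-split, and let $M\subset L$ be Levi subgroups of $G$. Let $P,P'$ be parabolics of $G$ with Levi factor $M$ such that $P\cap L=P'\cap L$. For every finite sheaf $A$ on $\mathrm{Bun}_M^\alpha$, there is a finite sheaf $B$ on the same component such that*

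$$\mathrm{Eis}_P(A\chi)\in\big\langle\mathrm{Eis}_{P'}(B\chi)\big\rangle\quad\text{for generic }\chi\in X_L.\tag{5.1}$$

The sheaf $B$ does not depend on $\chi$.

*Proof.* We use induction on $\dim M$, for all $G$ and $L$ simultaneously. Write $P=MU$ and $P'=MU'$.

**Step 1: $L=M$ and $\alpha=0$.** By dévissage, taking the direct sum of the resulting sheaves $B$, we may assume that $A=i_{c!}\pi$ with $\pi$ irreducible and $\kappa(c)=0$.

If $c$ is basic, then $c=1$. Proposition 3.2(3) gives $\mathrm{Eis}_P(A\chi)=i_{1!}\operatorname{Ind}_P^G(\pi\chi)$, and likewise for $P'$. By (2.2), we can take $B=A$.

If $c$ is not basic, write $A=\mathrm{Eis}_R^M(A_0)$ as in (3.2), with $A_0=i_{c_0!}\pi$. Here $\dim M_0<\dim M$. The parabolics $RU$ and $RU'$ have Levi factor $M_0$, and both meet $M$ in $R$. Apply the induction hypothesis to the pair $M_0\subset M$. It gives a finite sheaf $B_0$ on $\mathrm{Bun}_{M_0}^{\kappa(c_0)}$ such that, for generic $\chi\in X_M$,
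$$\mathrm{Eis}_P(A\chi)=\mathrm{Eis}_{RU}(A_0\chi)\in\langle\mathrm{Eis}_{RU'}(B_0\chi)\rangle=\big\langle\mathrm{Eis}_{P'}\big(\mathrm{Eis}_R^M(B_0)\chi\big)\big\rangle.$$
The sheaf $B=\mathrm{Eis}_R^M(B_0)$ is finite and lives on $\mathrm{Bun}_M^0$.

**Step 2: $L=M$ and $\alpha$ arbitrary.** Take $E=F$. Choose an irreducible representation $V$ of $\widehat G\rtimes W_F$ with $V_{-\alpha}\ne0$. This is possible because every character of a closed diagonalizable subgroup occurs in some representation of the ambient group.

The degrees $\beta$ occurring in $V$ define *distinct* characters of $X_M$. Indeed, they all have the same image in $\pi_1(G)_\Gamma$, so it is enough to see that the kernel of $\pi_1(M)_\Gamma\to\pi_1(G)_\Gamma$ is torsion-free. This kernel is generated by one class for each Galois orbit of simple coroots outside $M$, and these classes are linearly independent over $\mathbb Q$.

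Put $W=(V_{-\alpha})^\vee$ and $A_0=T_WA$, forgetting the Weil action. Then $A_0$ is finite and lives on $\mathrm{Bun}_M^0$. The trivial representation is a direct summand of $W^\vee\otimes W$, so

$$A\text{ is a direct summand of }T_{V_{-\alpha}}A_0.\tag{5.2}$$

Step 1 gives a finite sheaf $B_0$ on $\mathrm{Bun}_M^0$ such that

$$\mathrm{Eis}_P(A_0\chi)\in\langle\mathrm{Eis}_{P'}(B_0\chi)\rangle\quad\text{for generic }\chi\in X_M.\tag{5.3}$$

Fix a geometric Frobenius element $\mathrm{Fr}\in W_F$. It acts on the finite sheaf $T_{V|_M}(A_0\oplus B_0)$, where it satisfies a minimal polynomial. Let $S\subset\Lambda^\times$ be the finite set of roots. By Lemma 4.1, the action of $\mathrm{Fr}$ on each of
$$\mathrm{Eis}_P\big(T_{V_\beta}(A_0\chi)\big)\quad\text{and}\quad\mathrm{Eis}_{P'}\big(T_{V_\beta}(B_0\chi)\big)$$
is killed by a polynomial with roots in $\beta(\chi)S$. For generic $\chi$, these finitely many sets $\beta(\chi)S$ are pairwise disjoint.

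Fix such a $\chi$ for which (5.3) also holds. Define an exact endofunctor $\Phi$ of $D(\mathrm{Bun}_G)$ by localization:
$$\Phi(C)=T_V(C)\big[(\mathrm{Fr}-x)^{-1}:x\in\Lambda\setminus\alpha(\chi)^{-1}S\big].$$
In the filtration of Proposition 4.2, this localization leaves the piece with $\beta=-\alpha$ unchanged and kills every other piece. Therefore
$$\Phi\,\mathrm{Eis}_P(A_0\chi)\cong\mathrm{Eis}_P\big((T_{V_{-\alpha}}A_0)\chi\big),\qquad\Phi\,\mathrm{Eis}_{P'}(B_0\chi)\cong\mathrm{Eis}_{P'}\big((T_{V_{-\alpha}}B_0)\chi\big).$$
Apply $\Phi$ to (5.3) and use (5.2). We obtain (5.1) with $B=T_{V_{-\alpha}}B_0$. This sheaf is finite, lives on $\mathrm{Bun}_M^\alpha$, and is independent of $\chi$.

**Step 3: $L$ arbitrary.** Let $A_M$ be the maximal split central torus of $M$. Parabolics with Levi factor $M$ correspond to chambers for the root hyperplanes in $X_*(A_M)\otimes\mathbb R$. Join the chambers of $P$ and $P'$ by a generic line segment. Since $P\cap L=P'\cap L$, the segment crosses no hyperplane of a root in $L$.

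The assertion to be proved is transitive along a chain of parabolics. So we may assume that $P$ and $P'$ are adjacent, across a wall that does not belong to a root in $L$.

Their common face defines a parabolic $Q\supset P,P'$. Its Levi factor $M_1\supset M$ satisfies $\dim X_M-\dim X_{M_1}=1$ and $M_1\not\subset L$. The second condition means that the image of $X_L$ in $X_M$ is not contained in that of $X_{M_1}$. Hence $X_L\times X_{M_1}\to X_M$ is surjective.

Apply Step 2 with $M_1$ as the ambient group. It gives a finite sheaf $B$ on $\mathrm{Bun}_M^\alpha$ and a nonempty open set $\Omega\subset X_M$ with
$$\mathrm{Eis}^{M_1}_{P\cap M_1}(A\chi)\in\big\langle\mathrm{Eis}^{M_1}_{P'\cap M_1}(B\chi)\big\rangle\qquad(\chi\in\Omega).$$
This relation is preserved under twisting by $X_{M_1}$, so we may take $\Omega$ stable under $X_{M_1}$. The preimage of $\Omega$ in $X_L$ is then nonempty and open. Applying $\mathrm{Eis}_Q^G$ gives (5.1). ∎

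### Proof of Theorem 3(a)

By Proposition 3.2(2), it suffices to show that $\mathrm{Eis}_P(i_{c!}(\pi\chi))$ is supported on the stratum $b$ for generic $\chi\in X_M$. We may assume that $\pi$ is irreducible.

*Quasi-split groups.* Take $M_0,c_0,R$ as in (3.2), so that
$$\mathrm{Eis}_P(i_{c!}(\pi\chi))=\mathrm{Eis}_{RU}\big((i_{c_0!}\pi)\chi\big).$$
Let $Q$ be the parabolic of $G$ with Levi factor $M_0$ defined by a small generic perturbation of $-\nu_{c_0}$. Its unipotent radical has slopes $\ge0$ at $c_0$, and $Q\cap M=R$.

Apply Proposition 5.1 to $M_0\subset M$ and the parabolics $RU$ and $Q$. For generic $\chi\in X_M$, our sheaf lies in $\langle\mathrm{Eis}_Q(B\chi)\rangle$, with $B$ on the component of $c_0$.

Suppose its stalk at $b'$ is nonzero. Proposition 3.2(4) gives $d_{b'}\ge d_b$, and Proposition 3.2(1) gives $b'\le b$. Since $2\rho_G$ is strictly positive on positive coroots, $\nu_{b'}=\nu_b$. Hence $b'=b$.

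*Groups whose centre $Z$ is a torus.* Choose an inner twisting from $G$ to its quasi-split form that carries $(P,M)$ to a standard pair. Its cocycle takes values in the stabilizer $M/Z$ of the pair.

Since $H^1(\breve F,Z)=0$, the class of this cocycle in $H^1(F,M/Z)\subset B(M/Z)$ lifts to some $b_0\in B(M)$. The Newton point of $b_0$ is central in $G$. Twisting by $\mathcal E_{b_0}$ identifies the diagram $\mathrm{Bun}_M\leftarrow\mathrm{Bun}_P\to\mathrm{Bun}_G$ with the corresponding diagram for the quasi-split form [FS, §III.4]. This identification respects strata and unramified twists, so the support statement follows.

*Arbitrary groups.* Embed the centre $Z$ in a torus $T$, and put $G^\dagger=(G\times T)/Z$. Its centre is $T$. Let $M^\dagger,P^\dagger,c^\dagger,b^\dagger$ be the induced data, and let
$$f:\mathrm{Bun}_G\to\mathrm{Bun}_{G^\dagger},\qquad f_M:\mathrm{Bun}_M\to\mathrm{Bun}_{M^\dagger}$$
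be the natural maps. Since $G/P=G^\dagger/P^\dagger$, base change gives $f^*\mathrm{Eis}_{P^\dagger}\cong\mathrm{Eis}_Pf_M^*$.

The subgroup $M_c(F)T(F)$ of $M^\dagger_{c^\dagger}(F)$ is open, normal and of finite index. Extend $\pi$ to this subgroup by extending its central character from $Z(F)$ to $T(F)$, and induce. We get a finite length representation $\pi^\dagger$ whose restriction has $\pi$ as a direct summand.

A class in $B(M)$ is determined by $\nu$ and $\kappa$, so $c$ is the only preimage of $c^\dagger$ in its component. Thus $i_{c!}\pi$ is a direct summand of $f_M^*i_{c^\dagger!}\pi^\dagger$.

The map $X_{M^\dagger}\to X_M$ is surjective. By the previous case, for generic $\chi$ our sheaf is supported on preimages of $b^\dagger$. The only such preimage in the component of $b$ is $b$ itself. ∎

## 6. Passing to the Grothendieck group

### Proof of Theorem 3(b)

Let $\mathcal O$ be the coordinate ring of $X_M$, and let $\chi_{\mathcal O}$ be the universal unramified character. The sheaf $i_{c!}(\pi\otimes\chi_{\mathcal O})$ is ULA over $\mathcal O$ and lives on one component. By §2.5, its Eisenstein series is ULA over $\mathcal O$.

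Fix $b'\in B(G)$ and $\varphi\in C_c^\infty(G_{b'}(F))$, bi-invariant under an open pro-$p$ subgroup $K$. Then
$$\big(i_{b'}^*\mathrm{Eis}_P\,i_{c!}(\pi\otimes\chi_{\mathcal O})\big)^K$$
is a perfect complex of $\mathcal O$-modules with an endomorphism $\varphi$. All functors involved commute with derived extension of scalars. Hence
$$\chi\longmapsto\operatorname{tr}\big(\varphi\mid i_{b'}^*\mathrm{Eis}_P\,i_{c!}(\pi\chi)\big)$$
is a regular function on $X_M$.

If $b'\ne b$, this function vanishes generically by Theorem 3(a). If $b'=b$, it generically equals the regular function $\operatorname{tr}(\varphi\mid\operatorname{Ind}_{P_c}^{G_b}(\pi\chi))$. Since $X_M$ is irreducible, these equalities hold at $\chi=1$. Linear independence of characters finishes the proof. ∎

### Proof of Theorem 2

Let $C$ be a finite sheaf on $\mathrm{Bun}_M$ with an action of $W_E$. Use excision, truncation and Jordan–Hölder series, all equivariantly. They express $C$ as an iterated extension of shifts of objects $i_{c'!}\pi'\otimes\sigma$, where $\pi'$ is irreducible and $\sigma$ is a finite-dimensional representation of $W_E$. So Theorem 3(b) gives

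$$[i_{b'}^*\mathrm{Eis}_P(C)]=\sum_{c'\mapsto b'}\operatorname{Ind}_{M_{c'}}^{G_{b'}}[i_{c'}^*C]\tag{6.1}$$

as virtual representations of $G_{b'}(F)\times W_E$.

The functor $i_{b'}^*T_V$, with its Weil action, is exact on finite sheaves. The class of its value therefore depends only on the class of the argument. Theorem 3(b) and Proposition 4.2 give
$$\big[i_{b'}^*T_V\,i_{b!}\operatorname{Ind}_{P_c}^{G_b}\pi\big]=\big[i_{b'}^*T_V\mathrm{Eis}_P(i_{c!}\pi)\big]=\big[i_{b'}^*\mathrm{Eis}_P(T_{V|_M}i_{c!}\pi)\big].$$
Now apply (6.1) to $C=T_{V|_M}i_{c!}\pi$. ∎

When $b'=1$, the sum has only the term $c'=1$. Indeed, a class $c'\mapsto1$ has trivial Newton point, so it lies in the kernel of $H^1(F,M)\to H^1(F,G)$. This kernel is trivial because $G(F)\to(G/P)(F)$ is surjective.

For generic twists, the formula holds before taking Euler characteristics.

**Corollary 6.1.** *For generic $\chi\in X_M$, there is a $W_E$-equivariant isomorphism in $D(G(F))$*
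$$i_1^*T_V\,i_{b!}\operatorname{Ind}_{P_c}^{G_b}(\pi\chi)\cong\operatorname{Ind}_P^G\big(i_1^*T_{V|_M}\,i_{c!}(\pi\chi)\big).$$

*Proof.* By Theorem 3(a) and Proposition 4.2, the left side is filtered with pieces $i_1^*\mathrm{Eis}_P(T_{V_\beta}i_{c!}(\pi\chi))$. By Lemma 4.1, the sheaf underlying $T_{V_\beta}i_{c!}(\pi\chi)$ is the $\chi$-twist of a fixed finite sheaf. Apply Theorem 3(a) to the finitely many constituents of its stalks. For generic $\chi$, the strata $c'\ne1$ contribute zero. The stratum $c'=1$ occurs only for $\beta=\kappa(c)$, and Proposition 3.2(2) computes its contribution. ∎

## 7. Local Shimura varieties

We first express $\mathrm{Mant}$ in terms of $R_G$. This comparison is standard; we include it to fix the twists. Let $r_\mu$ be the representation of $\widehat G\rtimes W_E$ of highest weight $\mu$ in which $W_E$ fixes the highest weight line pointwise.

**Lemma 7.1.** *For a local Shimura datum $(G,b,\mu)$,*
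$$\mathrm{Mant}_{G,b,\mu}(\tau)=(-1)^{d_\mu+d_b}\,R_G(b,1,r_\mu)\big[\tau^\vee\delta_b^{-1/2}\big]^\vee(-d_\mu/2).$$
*If $b\notin B(G,\mu)$, then $R_G(b,1,r_\mu)=0$.*

*Proof.* The space $\mathcal M_K$, with its Weil descent datum, classifies modifications $\mathcal E_b\dashrightarrow\mathcal E'$ of type $\mu$ such that $\mathcal E'$ is trivial at all geometric points, together with a $K$-level structure on $\mathcal E'$. Such modifications exist only if $b\in B(G,\mu)$. See [SW, Lectures 23–24], where our $\mu$ is written $\mu^{-1}$.

Put $C_K=R\Gamma_c(\mathcal M_{K,\mathbb C_p},\Lambda)$. By [FS, §IX.3], this is a compact object of $D(G_b(F))$. It is the $!$-pushforward of $\Lambda$ to $\mathrm{Bun}_G^b\times\mathrm{Div}$ from the stack of modifications of type $\mu$ between $\mathrm{Bun}_G^b$ and $[*/K]$.

To compute $(i_1^*T_{r_\mu}i_{b!}\sigma)^K$, push forward from this stack first to $\mathrm{Bun}_G^b\times\mathrm{Div}$, then to $[*/G_b(F)]\times\mathrm{Div}$, and then to $\mathrm{Div}$. The second step is (2.1). The third is group homology, since $G_b(F)$ is unimodular. Thus
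$$(i_1^*T_{r_\mu}i_{b!}\sigma)^K\cong\big(C_K\otimes\sigma\delta_b^{1/2}\big)_{hG_b(F)}\,[d_\mu+d_b](d_\mu/2),$$
compatibly with $W_E$ and with Hecke correspondences in $K$.

Take $\sigma=\tau^\vee\delta_b^{-1/2}$. The linear dual of $(C_K\otimes\tau^\vee)_{hG_b(F)}$ is $R\mathrm{Hom}_{G_b(F)}(C_K,\tau)$. Compactness of $C_K$ shows that the groups $\mathrm{Ext}^j(H^i(C_K),\tau)$ are finite-dimensional and almost all zero. Taking Euler characteristics and the limit over $K$ gives the formula. ∎

### Proof of Theorem 1

Since $\mu$ is minuscule, the weights of $r_\mu$ form one Weyl orbit and have multiplicity one. Therefore

$$r_\mu|_L\cong\bigoplus_{\mu'}\operatorname{ind}_{\widehat L\rtimes W_{E_{\mu'}}}^{\widehat L\rtimes W_E}r_{\mu'},\tag{7.1}$$

where $\mu'$ runs over the $W_E$-orbits of $L$-conjugacy classes in $\mu$.

To check the Weil action in (7.1), write the $\widehat L$-highest weight $\mu'$ as $w\mu$ with $w$ of minimal length. The group $W_{E_{\mu'}}$ fixes $w$ and preserves the pinning, so it fixes the Tits lift of $w$. Hence it acts trivially on the weight line of $\mu'$.

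The Hecke operator of a summand of (7.1) is the Weil induction of $T_{r_{\mu'}}$, obtained by pushforward along $\mathrm{Div}^1_{E_{\mu'}}\to\mathrm{Div}^1_E$. By Lemma 7.1, only $\mu'\in I$ contribute to $R_L(b,1,r_\mu|_L)$.

Use superscripts to distinguish the invariants of $b$ in $G$ and in $L$. By hypothesis $\mathfrak u(\mathcal E_b)$ has positive slopes, so $\mathfrak g^+=\mathfrak l^+\oplus\mathfrak u(\mathcal E_b)$. Put $e=\deg\mathfrak u(\mathcal E_b)$. Then
$$d_b^G=d_b^L+e,\qquad\delta_b^G=\delta_b^L\,\delta_P^{-1}.$$
For $\mu'\in I$ we have $e=-\langle\xi_P,\mu'\rangle=\langle2\rho_G-2\rho_L,\mu'\rangle$, with the Borel subgroup chosen in §1. Writing $d_{\mu'}=\langle2\rho_L,\mu'\rangle$, we obtain

$$d_\mu-d_{\mu'}-e=2n(\mu').\tag{7.2}$$

Put $\sigma_G=\tau^\vee(\delta_b^G)^{-1/2}$ and $\sigma_L=\tau^\vee(\delta_b^L)^{-1/2}$, so that $\sigma_G=\sigma_L\delta_P^{1/2}$. Apply Theorem 2 with $M=L$ and $b'=1$, and then Lemma 4.1:
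$$R_G(b,1,r_\mu)[\sigma_G]=\sum_{\mu'\in I/W_E}\operatorname{ind}_{W_{E_{\mu'}}}^{W_E}\operatorname{Ind}_P^G\Big(R_L(b,1,r_{\mu'})[\sigma_L]\,\delta_P^{1/2}\Big)(-e/2).$$

Normalized induction commutes with contragredients, and $\operatorname{Ind}_P^G(\,\cdot\otimes\delta_P^{-1/2})=\operatorname{ind}_P^G$. Taking contragredients therefore gives
$$R_G(b,1,r_\mu)[\sigma_G]^\vee=\sum_{\mu'\in I/W_E}\operatorname{ind}_{P(F)\times W_{E_{\mu'}}}^{G(F)\times W_E}R_L(b,1,r_{\mu'})[\sigma_L]^\vee(e/2).$$

Now apply Lemma 7.1 on both sides:
$$\mathrm{Mant}_{G,b,\mu}(\tau)=\sum_{\mu'\in I/W_E}(-1)^{d_\mu-d_{\mu'}-e}\operatorname{ind}_{P(F)\times W_{E_{\mu'}}}^{G(F)\times W_E}\mathrm{Mant}_{L,b,\mu'}(\tau)\Big(\frac{d_{\mu'}+e-d_\mu}{2}\Big).$$
By (7.2), each sign is $+1$ and each Tate twist is $-n(\mu')$. This proves Theorem 1. ∎
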